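\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}

\begin{document}
\title{Controllability of a viscous fluid coupled with an undamped beam}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two-dimensional Navier--Stokes fluid in a periodic channel whose upper wall is an Euler--Bernoulli beam without structural damping. The control is a scalar force supported in an arbitrary open subset of the fluid, at distance $h$ from the beam. Earlier null controllability results require a damped beam, and then hold in any time. Without damping, we prove that the linearized system is null controllable if and only if $T>h/c_\nu$, where $c_\nu$ is an explicit function of the viscosity. We also prove that the nonlinear free-boundary system is locally null controllable for $T>K_\nu h$, where $K_\nu$ depends only on the viscosity. The spectrum splits into a parabolic family and an oscillatory family with exponentially small observation coefficients, and we separate the two by multipliers of Ingham--M\"untz type. The exponential loss in the nonlinear problem is absorbed by a fixed point argument in two Gevrey norms.
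\end{abstract}

\noindent{\bf Keywords:} Fluid--structure interaction, Navier--Stokes equations, undamped beam, null controllability, minimal time, Ingham--M\"untz inequality.

\section{Introduction}

A viscous fluid enclosed by an elastic wall is a standard model for blood flow, and a basic example of interaction between a parabolic equation and a conservative one. The known null controllability theorems add a viscoelastic term to the wall, which makes the whole system parabolic. This paper treats the purely elastic wall.

\paragraph{Fluid--beam system}
Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\nu>0$. The wall displacement $\eta(t,x)$ has zero mean, and the fluid fills $\Omega_{\eta(t)}=\{(x,y)\mid x\in\mathbb T,\ 0<y<1+\eta(t,x)\}$. The equations are
\begin{subequations}\label{NL}
\begin{align}
&\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla P=f\mathbf 1_\omega e_1,\qquad \dv u=0,\\
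&u(t,x,0)=0,\qquad u(t,x,1+\eta)=\partial_t\eta\,e_2,\\
&\partial_{t}^2\eta+\partial_x^4\eta=-e_2\cdot\sigma(t,x,1+\eta)\,(e_2-\partial_x\eta\,e_1),
\end{align}
\end{subequations}
where $\sigma=\nu(\nabla u+\nabla u^\top)-P\,\mathrm{id}$. The control $f$ is scalar, and $\omega$ is a nonempty open subset of $\Omega=\mathbb T\times(0,1)$. We set
$$
\Gamma=\mathbb T\times\{1\},\qquad h=\operatorname{dist}(\omega,\Gamma)\in[0,1).
$$

\paragraph{Linearized system}
The linearization at rest, posed in $\Omega$, is
\begin{subequations}\label{LIN}
\begin{align}
&\partial_tv-\nu\Delta v+\nabla p=f\mathbf 1_\omega e_1,\qquad \dv v=0,\\
&v|_{y=0}=0,\qquad v|_\Gamma=w\,e_2,\\
&\partial_t\eta=w,\qquad \partial_tw+\partial_x^4\eta=p|_\Gamma .
\end{align}
\end{subequations}

\paragraph{Related literature}
Control problems for a fluid with an elastic wall go back to Lions and Zuazua \cite{LiZ}, who studied approximate controllability. Raymond \cite{Ray} proved feedback stabilization for a damped beam. Buffe and Takahashi \cite{BuT1} obtained null controllability when the wall obeys a heat equation, as a first step toward the wave and plate equations. They then proved local null controllability in any time for \eqref{NL} with an added damping $-\delta\partial_t\partial_x^2\eta$, $\delta>0$, first with controls in the fluid and on the beam \cite{BuT2}, then with one scalar control in the fluid \cite{BuT3}. These are the closest earlier results; see also \cite{BDZ} for a heat equation coupled with a damped beam. For $\delta=0$, Badra and Takahashi \cite{BT} proved Gevrey regularity of the semigroup and constructed strong solutions. To our knowledge, null controllability for $\delta=0$ was open, even for \eqref{LIN}.

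Our starting point is the method of Lhachemi, Prieur and Tr\'elat \cite{LPT} for one-dimensional wave--heat cascades. They split the spectrum into two families, separate them by an Ingham--M\"untz inequality (see \cite{Han,ZZ}), and read off the controllable states from the size of the modal observation coefficients. The idea of controlling one family without disturbing the other appears in \cite{LZ,BKL}. Minimal times caused by small observation coefficients go back to \cite{Dol}.

\paragraph{Contributions and novelty}
Set
\begin{equation}\label{cnu}
\kappa_0=\sqrt{1+i/\nu}\quad(\Re\kappa_0>1),\qquad c_\nu=\frac\nu2\,(1+\Re\kappa_0).
\end{equation}
\begin{itemize}
\item System \eqref{LIN} is null controllable in the energy space if and only if $T>h/c_\nu$ (Theorem~\ref{thmL}). The critical time is included in the negative statement.
\item There is $K_\nu$, depending only on $\nu$, such that \eqref{NL} is locally null controllable in every time $T>K_\nu h$ (Theorem~\ref{thmNL}). We do not determine the best $K_\nu$.
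\end{itemize}
Two obstacles have to be overcome. First, the two-dimensional Stokes spectrum satisfies no gap condition, so the inequality used in \cite{LPT} does not apply. We use multipliers that vanish on the oscillatory family only, together with the Lebeau--Robbiano method \cite{LR,Mil}. Second, the source term method of \cite{LTT} needs controllability in arbitrarily small time, which fails when $h>0$. We run it with two Gevrey norms in time, linked by a tame estimate in the spirit of Nash and Moser.

\paragraph{Organization}
Section~\ref{secL} treats \eqref{LIN} and Section~\ref{secNL} treats \eqref{NL}. Section~\ref{secC} lists open problems. The appendices contain the linear well-posedness theory and the construction of the multipliers.

\section{Controllability of the linearized system}\label{secL}

Let $H^s_\sharp$ be the space of functions of $H^s(\mathbb T)$ with zero mean. We use complex spaces in the linear theory; for real data, the real part of a control is again a control. The energy space is
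$$
\cH=\{X=(v,\eta,w)\in L^2(\Omega)^2\times H^2_\sharp\times H^0_\sharp\mid \dv v=0,\ v_2|_{y=0}=0,\ v_2|_\Gamma=w\},
$$
with $\|X\|^2=\|v\|^2+\|\partial_x^2\eta\|^2+\|w\|^2$. It is the orthogonal sum of its Fourier modes $\cH_k$, $k\in\mathbb Z$. On $\cH_0$ we have $v=(v_1(y),0)$ and $\eta=w=0$, and the generator $\cA_0$ is $\nu\partial_y^2$ with Dirichlet conditions.

For $k\neq0$ we identify a function with its coefficient of $e^{ikx}$, so that $\nabla=(ik,\partial_y)$. We write $X=(U,\zeta)$ with $U=(v,w)$ and $\zeta=k^2\eta$. Since $\partial_yv_2=-ikv_1$ and $v_2(0)=0$,
\begin{equation}\label{trace}
\|v_2\|+|w|\leq2|k|\,\|v_1\|,\qquad |w|^2\leq|k|\,\|v\|^2 .
\end{equation}
Let $S_k$ be the self-adjoint operator, acting on $U$, defined by the form $\nu\|\nabla v\|^2$ with domain $\{v\in H^1,\ v(0)=0,\ v_1(1)=0\}$. It is positive and has compact resolvent. Define $b_k$ by $\langle U,b_k\rangle=w$. The weak form of \eqref{LIN} gives the generator
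$$
\cA_k(U,\zeta)=\big(-S_kU-k^2\zeta b_k,\ k^2\langle U,b_k\rangle\big),\qquad D(\cA_k)=D(S_k)\times\mathbb C .
$$
The operator $\cA=\bigoplus\cA_k$ generates a contraction semigroup, and \eqref{LIN} reads $\dot X=\cA X+\cB f$ with $\cB^*X=v_1|_\omega$. With $\cJ(v,\eta,w)=(v,-\eta,w)$, we have
\begin{equation}\label{sym}
\cA^*=\cJ\cA\cJ,\qquad \cB^*\cJ=\cB^*.
\end{equation}
Thus $\cA$ is self-adjoint for the indefinite form $[X,X']=\langle\cJ X,X'\rangle$.

\subsection{Spectral properties of $\cA$ and $\cA^*$}

Let $k\neq0$, $n=|k|$ and $\lambda\notin(-\infty,-\nu k^2)$. Let $(V,Q)$ be the solution of
$$
\lambda V-\nu\Delta V+\nabla Q=0,\quad \dv V=0,\quad V(0)=0,\quad V(1)=e_2 ,
$$
and define
\begin{equation}\label{Z}
Z_k(\lambda)=-Q(1)=\lambda\|V\|^2+\nu\|\nabla V\|^2,\qquad d_k(\lambda)=\lambda+Z_k(\lambda)+\frac{k^4}{\lambda}.
\end{equation}
Such a $\lambda\neq0$ is an eigenvalue of $\cA_k$ if and only if $d_k(\lambda)=0$, and the eigenvector is then $(v,\eta,w)=(V,1/\lambda,1)$.

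We also fix a divergence-free lifting $V^0$ of the boundary values of $V$. We take $V^0_2=\chi(n(1-y))$, where $\chi\in C_c^\infty([0,1))$ equals $1$ near $0$. Then $\|V^0\|_{H^j}\leq Cn^{j-1/2}$ for $j\leq2$.

\begin{lemma}\label{lemosc}
For $n=|k|$ large, $\cA_k$ has two eigenvalues $\lambda_n$ and $\overline{\lambda_n}$, which depend only on $n$, with
$$
\lambda_n=in^2-\tfrac\nu2\kappa_0(\kappa_0+1)\,n+O(1),\qquad \Re\lambda_n=-c_\nu n+O(1).
$$
The corresponding eigenvectors $\phi_k^\pm$, normalized by $w=1$, satisfy
$$
\zeta=\mp i+O(1/n),\qquad |v(y)|\leq Ce^{-n(1-y)},\qquad \|v\|_{H^2}+\|\nabla p\|\leq Cn^2 .
$$
On each compact subset of $(0,1)$, one has $|v_1(y)|\geq C^{-1}e^{-n(1-y)}$ for $n$ large.
\end{lemma}

\begin{proof}
Let $\lambda=in^2+n\mu$ with $\mu$ in a fixed disc. Put $\kappa=(n^2+\lambda/\nu)^{1/2}=n\kappa_0+O(1)$ and $s=1-y$. The function $\varphi=V_2$ solves
$$
(\partial_y^2-n^2)(\partial_y^2-\kappa^2)\varphi=0,\qquad \varphi(0)=\varphi'(0)=\varphi'(1)=0,\quad\varphi(1)=1 .
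$$
Moreover $V_1=i\varphi'/k$ and $Q=\nu(\varphi'''-\kappa^2\varphi')/n^2$. The function
$$
\varphi_\infty=\frac{\kappa e^{-ns}-ne^{-\kappa s}}{\kappa-n}
$$
satisfies the equation and the conditions at $y=1$. At $y=0$ it satisfies $|\varphi_\infty|+|\varphi_\infty'|/n=O(e^{-n})$.

Consider the matrix that gives the boundary values of $(\varphi,\varphi'/n)$ in terms of the coefficients of $e^{-ns},e^{-\kappa s},e^{-ny},e^{-\kappa y}$. It is block diagonal up to $O(e^{-n})$, and the determinants of its blocks tend to $\pm(\kappa_0-1)\neq0$. So $\varphi-\varphi_\infty$ is a combination of these four exponentials with coefficients $O(e^{-n})$. Hence
$$
V_1=\frac{ik}{n}\,\frac{\kappa\,(e^{-ns}-e^{-\kappa s})}{\kappa-n}+O(e^{-n}),\qquad Z_k(\lambda)=\frac{\nu\kappa(\kappa+n)}{n}+O(ne^{-n}).
$$
It follows that $d_k(\lambda)/n=2\mu+\nu\kappa_0(\kappa_0+1)+O(1/n)$, and Rouch\'e's theorem gives $\lambda_n$. We have $d_{-k}=d_k$ and $d_k(\bar\lambda)=\overline{d_k(\lambda)}$. The bounds on the eigenvectors follow from the formulas above, since $\Re\kappa_0>1$.
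\end{proof}

\begin{lemma}\label{lempar}
For every $k\neq0$ there is an $\cA_k$-invariant, $[\cdot,\cdot]$-orthogonal decomposition $\cH_k=E_k\oplus M_k$ with $\dim E_k<\infty$, and $E_k=\operatorname{span}(\phi_k^+,\phi_k^-)$ for $|k|$ large. It has the following properties, with $C$ independent of $k$.
\begin{enumerate}
\item The two projections have norm at most $C$, and $[X,X]\geq C^{-1}\|X\|^2$ on $M_k$.
\item On $(M_k,[\cdot,\cdot])$, the operator $\cA_k$ is self-adjoint and negative. It has at most $2+C\sqrt\Lambda$ eigenvalues in $[-\Lambda,0)$, counted with multiplicity. For $|k|$ large it has none in $[-\nu k^2,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=|k|$ be large. The velocity part of $\phi_k^\pm$ has norm $O(n^{-1/2})$, so $[\phi_k^\pm,\phi_k^\pm]\to0$ and $[\phi_k^+,\phi_k^-]\to2$. Therefore $E_k$ and its $[\cdot,\cdot]$-orthogonal $M_k$ are complementary, with uniformly bounded projections. For $X\in M_k$, the two relations $[X,\phi_k^\pm]=0$ give $|\zeta|\leq Cn^{-1/2}\|X\|$. Hence $[X,X]=\|X\|^2-2|\zeta|^2\geq\|X\|^2/2$.

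For the finitely many other $k$, note that $[\cdot,\cdot]$ has one negative square on $\cH_k$. By Pontryagin's theorem \cite{Pon}, an operator that is self-adjoint for such a form has an eigenvector $X$ with $[X,X]\leq0$. Let $\lambda$ be its eigenvalue, and let $E_k$ and $M_k$ be the range and kernel of the Riesz projection for $\{\lambda,\bar\lambda\}$. This projection is $[\cdot,\cdot]$-self-adjoint. So $E_k$ is nondegenerate and contains a negative vector, and $M_k$ is uniformly positive. This proves Item 1 and the self-adjointness.

An eigenvector in $M_k$ has $U\neq0$, so its eigenvalue satisfies $\lambda\|X\|^2=-\nu\|\nabla v\|^2<0$. In the span of the eigenvectors with eigenvalue in $[-\Lambda,0)$, consider the subspace $\{w=\zeta=0\}$, which has codimension at most two. There $v\in H^1_0$ and $\nu\|\nabla v\|^2=-[\cA_kX,X]\leq\Lambda\|v\|^2$. By the min--max principle for $-\partial_y^2$, this subspace has dimension at most $C\sqrt\Lambda$.

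Finally, let $\lambda\in[-\nu k^2,0)$. Then $V$ minimizes $\lambda\|v\|^2+\nu\|\nabla v\|^2$ among divergence-free fields with its boundary values. Thus $Z_k(\lambda)\leq\nu\|\nabla V^0\|^2\leq Cn$, and $d_k(\lambda)\leq Cn-n^2/\nu<0$ for $n$ large.
\end{proof}

Fix $n_0$ so large that the statements for large $|k|$ hold for $|k|\geq n_0$, and that
$$
\Im\lambda_{n+1}-\Im\lambda_n\geq n,\qquad |\Re\lambda_n|\leq\Im\lambda_n\qquad\forall n\geq n_0 .
$$
For large $|k|$ the only nonreal eigenvalues of $\cA_k$ are $\lambda_{|k|}$ and its conjugate. So we may also assume that no $\lambda_n$ with $n\geq n_0$ is an eigenvalue of an $\cA_k$ with $|k|<n_0$.

Put $\lambda_{-n}=\overline{\lambda_n}$ and $\mathbb I=\{n\in\mathbb Z\mid|n|\geq n_0\}$. Then
\begin{equation}\label{gap}
|\lambda_n-\lambda_j|\geq C^{-1}|n-j|^2,\qquad \sqrt{|\lambda_n|}=|n|+O(1)\qquad\forall n,j\in\mathbb I .
\end{equation}
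Let $\Pi_n$ be the spectral projection for $\lambda_n$. It has rank two, corresponding to $k=\pm n$, and is bounded uniformly in $n$. Let $\Pi_{\rm p}=\mathrm{id}-\sum_{n\in\mathbb I}\Pi_n$. Its range is the parabolic space
$$
\cH_{\rm p}=\cH_{\rm fin}\oplus\cH_+,\qquad \cH_{\rm fin}=\bigoplus_{0<|k|<n_0}E_k,\qquad \cH_+=\cH_0\oplus\bigoplus_{k\neq0}M_k .
$$
The space $\cH_{\rm fin}$ is finite-dimensional. On $\cH_+$, the form $[\cdot,\cdot]$ is an equivalent inner product for which $\cA$ is self-adjoint and negative. By \eqref{sym}, $\Pi_n^*=\cJ\Pi_{-n}\cJ$ and $\Pi_{\rm p}^*=\cJ\Pi_{\rm p}\cJ$.

\subsection{Null controllability and observability properties}
\subsubsection{Preliminaries}

Fix $h'>h$ and an open rectangle $\omega_0=\omega_1\times\omega_2$ whose closure lies in $\omega\cap\{1-y<h'\}$. All the controls that we construct are supported in $\omega_0$. We first estimate the observation coefficients of the oscillatory modes.

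\begin{lemma}\label{lemobs}
For $n\in\mathbb I$ and $X\in\Ran\Pi_n$, there is $g\in L^2(\omega_0)$, linear in $X$, such that $\Pi_n\cB g=X$ and $\|g\|\leq Ce^{h'|n|}\|X\|$.
\end{lemma}

\begin{proof}
By duality and \eqref{sym}, it suffices to prove $\|X\|\leq Ce^{h'|n|}\|v_1\|_{L^2(\omega_0)}$ on each eigenspace. There $v_1=\frac in\varphi'(y)(a_+e^{inx}-a_-e^{-inx})$, and $\|X\|^2$ is comparable to $|a_+|^2+|a_-|^2$. The integral of $|a_+e^{inx}-a_-e^{-inx}|^2$ over $\omega_1$ is at least $C^{-1}(|a_+|^2+|a_-|^2)$. For large $|n|$, Lemma~\ref{lemosc} gives the claim. For the remaining $n$, it suffices that $\varphi'$ is analytic and not identically zero.
\end{proof}

We turn to the parabolic family. Combining a one-dimensional estimate with a spectral inequality in the other variable is an idea used in \cite{BBGO,BuT3}.

\begin{lemma}\label{lemLR}
For $\ell>0$ small and $X_0\in\cH_{\rm p}$, there is $f_0\in L^2((0,\ell)\times\omega_0)$, linear in $X_0$, with $\|f_0\|\leq e^{C/\ell}\|X_0\|$, such that the solution starting at $X_0$ satisfies $\Pi_{\rm p}X(\ell)=0$.
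\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem 2.2]{Mil}. Let $e^{t\cA}$ be a strongly continuous semigroup on a Hilbert space, let $\mathcal C,\mathcal C_0$ be bounded observation operators, and let $(\mathcal E_\Lambda)$ be a nondecreasing family of closed invariant subspaces. Assume that
\begin{itemize}
\item[(a)] $\|e^{t\cA}X\|\leq Ce^{-\Lambda t}\|X\|$ for $X\perp\mathcal E_\Lambda$;
\item[(b)] $\|\mathcal C_0X\|\leq Ce^{C\sqrt\Lambda}\|\mathcal CX\|$ for $X\in\mathcal E_\Lambda$;
\item[(c)] $\|e^{\ell\cA}X\|^2\leq Ce^{C/\ell}\int_0^\ell\|\mathcal C_0e^{t\cA}X\|^2\,dt$ for all $X$ and small $\ell$.
\end{itemize}
Then (c) holds with $\mathcal C$ in place of $\mathcal C_0$, with another constant.

We work in $\cH_{\rm p}$, with an equivalent inner product that equals $[\cdot,\cdot]$ on $\cH_+$ and makes $\cH_{\rm fin}$ orthogonal to $\cH_+$. Take $\mathcal CX=v_1|_{\omega_0}$ and $\mathcal C_0X=(v,w)$. Let $\mathcal E_\Lambda$ be spanned by $\cH_{\rm fin}$ and by the eigenvectors in $\cH_+$ with eigenvalue at least $-\Lambda$. Then (a) holds.

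\emph{Proof of (b).} The Tur\'an--Nazarov inequality \cite{Naz} states that a sum $g$ of $N$ exponentials $a_je^{z_jt}$ satisfies
$$
\sup_I|g|\leq e^{|I|\max|\Re z_j|}\,(C|I|/|E|)^{N-1}\sup_E|g|
$$
for every interval $I$ and every $E\subset I$ of positive measure. By a limiting argument, it holds for solutions of constant coefficient differential equations of order $N$ with characteristic roots $z_j$. By Chebyshev's inequality it also holds with $L^2$ norms on a fixed subinterval, with another constant.

Let $\Lambda\geq1$ and $X\in\mathcal E_\Lambda$. By Lemma~\ref{lempar}, $v_1$ is a trigonometric polynomial in $x$ of degree at most $C\sqrt\Lambda$. The vorticity of $\cA X$ is $\nu\Delta$ applied to the vorticity of $X$. So the $k$th Fourier coefficient of $v_1$ is annihilated by
$$
(\partial_y^2-k^2)\prod_j\big(\nu(\partial_y^2-k^2)-\mu_j\big),
$$
where the $\mu_j$ are the eigenvalues of $\cA_k$ on $\mathcal E_\Lambda\cap\cH_k$, repeated according to their algebraic multiplicity. By Lemma~\ref{lempar}, the order of this operator and the moduli of its characteristic roots are at most $C\sqrt\Lambda$.

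Apply the inequality in $y$ for each $k$, then Parseval's identity, then the inequality in $x$ for each $y\in\omega_2$. This gives
$$
\|v_1\|_{L^2(\Omega)}\leq e^{C\sqrt\Lambda}\|v_1\|_{L^2(\mathbb T\times\omega_2)}\leq e^{C'\sqrt\Lambda}\|v_1\|_{L^2(\omega_0)} .
$$
With \eqref{trace}, we obtain (b).

\emph{Proof of (c).} For $k=0$ and for $|k|\geq n_0$, the states in $\cH_{\rm p}\cap\cH_k$ satisfy $|\zeta|\leq\|U\|$. For each of the other $k$, fix $\Theta\in D(S_k)$ with $\langle b_k,\Theta\rangle=1$. Along a free trajectory,
$$
k^2\zeta=-\tfrac{d}{dt}\langle U,\Theta\rangle-\langle U,S_k\Theta\rangle,\qquad \dot\zeta=k^2w .
$$
Integrate the first identity against a bump function of mass one in $(0,\ell)$, and use the second. This gives $\sup_{(0,\ell)}|\zeta|\leq C\ell^{-3/2}\|U\|_{L^2(0,\ell)}$. Since the energy is nonincreasing, (c) follows.

By \eqref{sym}, the resulting observability inequality also holds for $\cA^*$ on $\Ran\Pi_{\rm p}^*$. The lemma is its dual statement.
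\end{proof}

We now combine the two families. For a smooth function $g$ of time and $R\geq0$, set
$$
|g|_R=\sum_{m\geq0}\frac{R^{2m}}{(2m)!}\sup_t\|\partial_t^mg(t)\| .
$$
Leibniz's rule gives $|g_1g_2|_R\leq|g_1|_R|g_2|_R$. If $\Re\lambda\leq0$, then $|e^{\lambda t}|_R\leq\cosh(R\sqrt{|\lambda|})$ on $t\geq0$.

\begin{proposition}\label{propcontrol}
There is $\ell_0>0$ with the following property. Let $0<\ell\leq\ell_0$ and $\mathbb J\subset\mathbb I$. Let $X_0\in\cH$ satisfy $\sum_{n\in\mathbb J}e^{h'|n|}\|\Pi_nX_0\|<\infty$. Then there is $f\in L^2((0,5\ell)\times\omega_0)$, linear in $X_0$, such that the solution starting at $X_0$ satisfies
$$
X(5\ell)=e^{5\ell\cA}\sum_{n\in\mathbb I\setminus\mathbb J}\Pi_nX_0 .
$$
If $\mathbb J$ is finite, then $f\in C_c^\infty((0,5\ell);L^2(\omega_0))$ and, for every $R\geq0$,
\begin{equation}\label{cost}
|f|_R\leq C_Re^{C_R\ell^{-2}}\Big(\|X_0\|+\sum_{n\in\mathbb J}e^{h'|n|}\cosh\big(R\sqrt{|\lambda_n|}\big)\|\Pi_nX_0\|\Big).
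\end{equation}
\end{proposition}

\begin{proof}
We use the multipliers of Lemma~\ref{lemmult} in Appendix~\ref{appB}, and write $\hat\theta(z)=\int\theta(t)e^{-zt}\,dt$.

\emph{Step 1: the oscillatory family.} For $n\in\mathbb J$, let $\theta_n\in C_c^\infty(-\ell,\ell)$ be the multiplier with zeros $\lambda_j-\lambda_n$, $j\in\mathbb I\setminus\{n\}$. By \eqref{gap}, its bounds are uniform in $n$. Let $g_n$ be given by Lemma~\ref{lemobs} for $\Pi_nX_0$, and put
$$
f_n(t)=-\theta_n(t-\ell)\,e^{\lambda_nt}g_n .
$$
Since $\hat\theta_n(\lambda_j-\lambda_n)=\delta_{jn}$, we have
$$
\Pi_j\int_0^{2\ell}e^{(2\ell-t)\cA}\cB f_n(t)\,dt=-\delta_{jn}\,e^{2\ell\lambda_n}\Pi_nX_0 .
$$
So the control $\sum_{n\in\mathbb J}f_n$, applied on $(0,2\ell)$, cancels the modes in $\mathbb J$ and does not affect the other oscillatory modes. The series converges in $L^2$, and it satisfies \eqref{cost} when $\mathbb J$ is finite. Let $X_1$ be the state at time $2\ell$. We now move the origin of time to $2\ell$.

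\emph{Step 2: the parabolic family.} Let $\theta$ be the multiplier with zeros $\lambda_n$, $n\in\mathbb I$. For real $z$, we have $|1-z/\lambda_n|\geq2^{-1/2}$ for all $n$, and $\log|1-z/\lambda_n|\geq-2|z/\lambda_n|$ when $|\lambda_n|\geq2|z|$. With \eqref{thetahat}, this gives $|\hat\theta(z)|\geq e^{-C\sqrt{|z|}}$ on the real axis.

On $\cH_{\rm fin}$, the matrix $\hat\theta(\cA)$ has a uniformly bounded inverse for $\ell\leq\ell_0$, because no $\lambda_n$ is an eigenvalue there. By the spectral theorem on $\cH_+$, the vector
$$
X_2=e^{\ell\cA}\hat\theta(\cA)^{-1}\Pi_{\rm p}X_1
$$
is well defined, and $\|X_2\|\leq Ce^{C/\ell}\|X_1\|$.

Let $f_0$ be given by Lemma~\ref{lemLR} for $X_2$, and put $f=\theta(\cdot-\ell)*f_0$. This control is supported in $(0,3\ell)$, and
$$
\int_0^{3\ell}e^{(3\ell-t)\cA}\cB f(t)\,dt=G(\cA)\int_0^\ell e^{(\ell-t)\cA}\cB f_0(t)\,dt,\qquad G(z)=e^{\ell z}\hat\theta(z).
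$$
Here $G(\cA)=\int_0^{2\ell}\theta(s-\ell)e^{(2\ell-s)\cA}\,ds$ vanishes on every $\Ran\Pi_n$. So the right-hand side equals $-G(\cA)e^{\ell\cA}X_2=-e^{3\ell\cA}\Pi_{\rm p}X_1$. Thus $f$ cancels the parabolic component and affects no oscillatory mode. Finally $|f|_R\leq|\theta|_R\|f_0\|_{L^1L^2}$, which gives \eqref{cost}.
\end{proof}

\subsubsection{Main result on the linearized system}

\begin{theorem}\label{thmL}
Let $\omega\subset\Omega$ be a nonempty open set, let $h=\operatorname{dist}(\omega,\Gamma)$, and let $c_\nu$ be given by \eqref{cnu}.
\begin{enumerate}
\item If $T>h/c_\nu$, then every $X_0\in\cH$ can be steered to $0$ at time $T$ by a control $f\in L^2((0,T)\times\omega)$.
\item If $0<T\leq h/c_\nu$, then \eqref{LIN} is not null controllable in $\cH$, even with vector-valued forces supported in $\omega$.
\item For any $T>0$, a state $X_0\in\cH$ can be steered to $0$ at time $T$ as soon as $\sup_ne^{a|n|}\|\Pi_nX_0\|<\infty$ for some $a>h-c_\nu T$.
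\end{enumerate}
\end{theorem}

\begin{proof}
For Item 3, choose $h'$ and $\ell\leq\min(\ell_0,T/5)$ with $h<h'<a+c_\nu(T-5\ell)$. Let the system evolve freely up to time $T-5\ell$. By Lemma~\ref{lemosc}, the state then satisfies the assumption of Proposition~\ref{propcontrol} with $\mathbb J=\mathbb I$. Item 1 is the case $a=0$.

For Item 2, null controllability would imply $\|X(T)\|\leq C\|v\|_{L^2((0,T)\times\omega)}$ for all solutions of $\dot X=\cA^*X$. Take $X(t)=e^{\lambda_nt}\cJ\phi_n^+$. By Lemma~\ref{lemosc}, $\|X(T)\|\geq C^{-1}e^{-c_\nu nT}$, whereas
$$
\int_0^T\!\!\int_\omega|v|^2\leq C\int_0^\infty e^{-2c_\nu nt}\,dt\int_h^1e^{-2ns}\,ds\leq Cn^{-2}e^{-2nh}.
$$
Letting $n\to\infty$ gives a contradiction when $c_\nu T\leq h$.
\end{proof}

\begin{remark}[Origin of the minimal time]
The $n$th oscillatory mode decays like $e^{-c_\nu|n|t}$, and its observation coefficient is $e^{-h|n|}$ up to subexponential factors. The minimal time is the ratio of the two rates. Structural damping makes the decay rate quadratic in $n$, which explains why no time condition appears in \cite{BuT2,BuT3}.
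\end{remark}

\section{Controllability of the nonlinear system}\label{secNL}

\subsection{Abstract formulation}

We use the spaces
\begin{align*}
Y_-&=L^2(\Omega)^2\times H^{3/2}_\sharp\times H^{-1/2}_\sharp, & Y&=L^2(\Omega)^2\times H^{5/2}_\sharp\times H^{1/2}_\sharp,\\
Y_0&=H^1(\Omega)^2\times H^{5/2}_\sharp\times H^{1/2}_\sharp, & Y_+&=H^2(\Omega)^2\times H^{7/2}_\sharp\times H^{3/2}_\sharp ,
\end{align*}
which are close to those of \cite{BT}. A \emph{trajectory} is a function $X(t)=(v,\eta,w)$ with $\dv v=0$, $v|_{y=0}=0$ and $v|_\Gamma=we_2$, together with a pressure $p$ defined up to a function of time. We set
\begin{gather*}
\|X(t)\|_+=\|X(t)\|_{Y_+}+\|\partial_tX(t)\|_{Y_-}+\|\nabla p(t)\|_{L^2},\qquad\|X(t)\|_0=\|X(t)\|_{Y_0},\\
\|X\|_{\cX(I)}=\big\|\,\|X\|_+\big\|_{L^2(I)}+\big\|\,\|X\|_0\big\|_{L^\infty(I)},\\
\cP X=\big(\partial_tv-\nu\Delta v+\nabla p,\ \partial_t\eta-w,\ \partial_tw+\partial_x^4\eta-p|_\Gamma\big).
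\end{gather*}
The last component is taken modulo constants, since the mean of the beam equation only fixes the additive constant in the pressure.

The equation $\cP X=F$ is the strong form of $\dot X=\cA X+\mathbb PF$, where $\mathbb P$ is the orthogonal projection onto $\cH$. In this section we also write $\cB f$ for $(f\mathbf 1_\omega e_1,0,0)$. Let $\cD$ be the space of elements of $H^1(\Omega)^2\times H^3_\sharp\times H^1_\sharp$ that satisfy the divergence and boundary conditions above. The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{lemmax}
For $X_0\in\cD$ and $F\in L^2(0,T;Y)$, the solution of $\cP X=F$, $X(0)=X_0$ satisfies
$$
\|e^{-t}X\|_{\cX(0,T)}\leq C\big(\|X_0\|_\cD+\|e^{-t}F\|_{L^2(0,T;Y)}\big),
$$
where $C$ depends only on $\nu$.
\end{lemma}

We denote by $\cR F$ the solution with zero initial state.

To flatten the fluid domain, set $\Phi(t,x,y)=(x,y(1+\eta))$ and $p=P\circ\Phi$. Define $v$ by
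$$
u\circ\Phi=\Big(\frac{v_1}{1+\eta},\ v_2+\frac{y\,\eta_x\,v_1}{1+\eta}\Big).
$$
Then $(\dv u)\circ\Phi=\dv v/(1+\eta)$, and $v$ satisfies the boundary conditions of a trajectory. The derivatives $\partial_t,\partial_x,\partial_y$ in the moving domain become
$$
\partial_t-\frac{yw}{1+\eta}\partial_y,\qquad \partial_x-\frac{y\eta_x}{1+\eta}\partial_y,\qquad \frac1{1+\eta}\partial_y .
$$
Composing the momentum equation with $\Phi$, and still writing $f$ for $(f\mathbf 1_\omega)\circ\Phi$, we turn \eqref{NL} into
\begin{equation}\label{abs}
\cP X=\cN(X)+(fe_1,0,0).
\end{equation}
A \emph{strong solution} of \eqref{NL} is one for which $X\in\cX(0,T)$ and $\sup|\eta|<1$.

\begin{lemma}\label{lemN}
For small $\|X\|_0$, one has $\cN(X)=\sum_{q\geq2}\cN_q(X,\dots,X)$, where $\cN_q$ is a $q$-linear differential expression with time-independent coefficients. At each time,
\begin{equation}\label{multi}
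\|\cN_q(X_1,\dots,X_q)\|_Y\leq C^q\sum_{i}\|X_i\|_+\prod_{l\neq i}\|X_l\|_0 .
\end{equation}
\end{lemma}

\begin{proof}
Expand the powers of $(1+\eta)^{-1}$ in series. The first component of $\cN$ is then a sum of monomials of degree at least two. Each is a monomial in $(y,\eta,\eta_x)$ multiplied by
\begin{itemize}
\item either one entry of $\partial_tv$, $\nabla^2v$ or $\nabla p$;
\item or at most one factor among $\nabla v,w_x,\eta_{xxx}$, and at most three factors among $v,w,\eta_{xx}$.
\end{itemize}
The norm $\|X\|_0$ controls $\eta,\eta_x$ in $L^\infty$ and $v,w,\eta_{xx}$ in $L^8$. The norm $\|X\|_+$ controls $\partial_tv,\nabla^2v,\nabla p$ in $L^2$ and $\nabla v,w_x,\eta_{xxx}$ in $L^8$. H\"older's inequality gives \eqref{multi} for this component.

The second component is zero. Differentiating the boundary condition along the beam and using $\dv u=0$, one finds that the third component is
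$$
-\nu\eta_x\Big(\frac{1+\eta_x^2}{(1+\eta)^2}\,\partial_yv_1|_\Gamma-w_x\Big).
$$
Here $\partial_yv_1|_\Gamma$ and $w_x$ are bounded in $H^{1/2}$ by $C\|X\|_+$. The functions $\eta$ and $\eta_x$ are bounded in $H^{3/2}$ by $\|X\|_0$, so they are multipliers of $H^{1/2}$.
\end{proof}

\subsection{Gevrey norms and controllability spaces}

For a trajectory $X$ on an interval $I$, set
$$
|X|_{R,I}=\sum_{m\geq0}\frac{R^{2m}}{(2m)!}\|\partial_t^mX\|_{\cX(I)} .
$$
For a source $F$, define $|F|_{R,I}$ in the same way, using $L^2(I;Y)$.

\begin{lemma}\label{lemtame}
There is $C$, independent of $R$ and $I$, such that
$$
|\cN_q(X_1,\dots,X_q)|_{R,I}\leq C^q\sum_i|X_i|_{R,I}\prod_{l\neq i}|X_l|_{3R/4,I} .
$$
\end{lemma}

\begin{proof}
Apply Leibniz's rule and \eqref{multi}. Let $m=m_1+\dots+m_q$, and let $m_i$ be the largest summand. Then
$$
\frac{m!}{\prod_lm_l!}\cdot\frac{\prod_l(2m_l)!}{(2m)!}\leq\frac{\prod_lm_l!}{m!}\leq\prod_{l\neq i}2^{-m_l}\leq\prod_{l\neq i}(3/4)^{2m_l}.
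$$
The first inequality holds because the multinomial coefficient of $(2m_l)$ is at least the square of that of $(m_l)$. The second follows from $\binom{a+b}{b}\geq2^b$ for $a\geq b$. Summing over $(m_l)$ gives the result.
\end{proof}

The uncontrolled system gains Gevrey regularity in time, with a radius that grows linearly.

\begin{lemma}\label{lemsmooth}
There is $\varepsilon_0>0$, depending only on $\nu$, with the following property. For every $T>0$ and every sufficiently small $X_0\in\cD$, equation \eqref{abs} with $f=0$ has a solution $X^{\rm fr}$ starting at $X_0$ such that
$$
\|X^{\rm fr}\|_{\cX(0,T)}+|X^{\rm fr}|_{\varepsilon_0t_0,(t_0,T)}\leq C_T\|X_0\|_\cD\qquad\forall t_0\in(0,T).
$$
\end{lemma}

\begin{proof}
Let $\psi_m=e^{-t}t^{2m}$. On $(0,T)$, define
$$
e_m(X)=\big\|\psi_m\|\partial_t^mX\|_+\big\|_{L^2}+\big\|\psi_m\|\partial_t^mX\|_0\big\|_{L^\infty},\qquad e'_m(F)=\|\psi_m\partial_t^mF\|_{L^2Y}.
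$$
Suppose that $\cP X=F$, $X(0)=X_0$, and that all the $e'_m(F)$ are finite. For $m\geq1$,
$$
\cP(t^{2m}\partial_t^mX)=t^{2m}\partial_t^mF+2m\,t^{2m-1}\partial_t^mX .
$$
Assume first that only finitely many Fourier modes are present. The norms of $Y$ and $Y_-$ are then equivalent. If $e_{m-1}(X)<\infty$, the right-hand side lies in $L^2Y$ and $t^{2m}\partial_t^mX$ has zero trace at $t=0$. Lemma~\ref{lemmax} then shows that $e_m(X)$ is finite and
$$
e_m(X)\leq Ce'_m(F)+Cm\,\|e^{-t}t^{2m-1}\partial_t^mX\|_{L^2Y}.
$$
Since $\|\cdot\|_Y^2\leq C\|\cdot\|_{Y_+}\|\cdot\|_{Y_-}$, the last norm is at most $C(e_m(X)\,e_{m-1}(X))^{1/2}$. Therefore
$$
e_m(X)\leq C_1e'_m(F)+C_1m^2e_{m-1}(X),
$$
where $C_1$ depends only on $\nu$. This inequality extends to general data by truncation of the Fourier series.

Choose $\varepsilon_0$ with $C_1\varepsilon_0^2\leq1$. Since $m^2/(2m(2m-1))\leq1/2$, summation gives
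$$
\sum_m\frac{\varepsilon_0^{2m}}{(2m)!}e_m(X)\leq C\|X_0\|_\cD+C\sum_m\frac{\varepsilon_0^{2m}}{(2m)!}e'_m(F).
$$
The weights satisfy $t^{2m}=\prod_lt^{2m_l}$. So the proof of Lemma~\ref{lemtame} shows that $\cN_q$ has norm at most $C_T^q$ between the Banach spaces defined by these two series. The contraction principle gives $X^{\rm fr}$. The stated estimate follows because $t\geq t_0$ on $(t_0,T)$.
\end{proof}

We can now define the spaces in which the control problem is solved. Let $t_0<T$ and $R>8h$. Put $r=3R/4$, and choose numbers
\begin{equation}\label{param}
h<h'<\beta<\alpha<R/4-h' .
\end{equation}
Let $\omega_0$ be a rectangle associated with $h'$. Let $t_0<t_1<\cdots$ tend to $T$, with $t_{j+1}-t_j$ proportional to $(j+1)^{-2}$. Set $I_j=(t_j,t_{j+1})$ and $N_j=j^5$. For trajectories and sources that are smooth in time on $[t_0,T)$, define
\begin{align*}
\|X\|_{\mathfrak X}&=\sup_{j\geq0}\big(e^{\alpha N_j}|X|_{r,I_j}+e^{-\beta N_j}|X|_{R,I_j}\big),\\
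\|F\|_{\mathfrak F}&=\sup_{j\geq0}\big(e^{2\alpha N_j}|F|_{r,I_j}+e^{(\alpha-\beta)N_j}|F|_{R,I_j}\big).
\end{align*}
Let $\mathfrak X$ and $\mathfrak F$ be the Banach spaces of elements of finite norm whose time derivatives of every order $m\geq0$ vanish at $t_0$. An element of $\mathfrak X$ decays at radius $r$ as $t\to T$, but it may grow at radius $R$. Lemma~\ref{lemtame}, used at both radii, gives
\begin{equation}\label{NXF}
\|\cN_q(X_1,\dots,X_q)\|_{\mathfrak F}\leq C^q\prod_l\|X_l\|_{\mathfrak X}\qquad\forall q\geq2 .
\end{equation}

\begin{proposition}\label{propsource}
There is a bounded linear map $F\mapsto(X,f)$ from $\mathfrak F$ to $\mathfrak X\times L^2((t_0,T)\times\omega_0)$ such that $\cP X=F+\cB f$.
\end{proposition}

\begin{proof}
Let $\|F\|_{\mathfrak F}\leq1$. For $j\geq1$, we write $a_j\lesssim b_j$ if $a_j\leq e^{Cj^4}b_j$. Such factors absorb powers of $N_j$, the quantities $e^{C|I_j|^{-2}}$, and bounded shifts of the index in $e^{CN_j}$. We omit the interval from a norm when it is $(t_0,T)$.

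\emph{Step 1: splitting the source.} Using primitives of the bump functions of Appendix~\ref{appB}, take a partition of unity $(\chi_j)_{j\geq1}$ on $[t_0,T)$ with $|\chi_j|_R\lesssim1$. We take $\chi_1$ supported in $[t_0,t_2)$, and $\chi_j$ supported in $(t_{j-1},t_{j+1})$ for $j\geq2$. Extended by zero, $F_j=\chi_jF$ is smooth on $\mathbb R$. Since $\alpha>\beta$,
\begin{equation}\label{Fj}
|F_j|_r\lesssim e^{-2\alpha N_j},\qquad\sum_j|F_j|_R\leq C .
\end{equation}
For $\xi\in\cH$ and $\rho\in\{r,R\}$, put
$$
\langle\xi\rangle_\rho=\|\xi\|+\sup_{n\in\mathbb I}\cosh\big(\rho\sqrt{|\lambda_n|}\big)\|\Pi_n\xi\| .
$$
For $t\geq t_{j+1}$ and $m\geq0$, integration by parts gives
$$
\lambda_n^m\,\Pi_n\cR F_j(t)=\int_{t_0}^te^{\lambda_n(t-s)}\,\Pi_n\mathbb P\,\partial_s^mF_j(s)\,ds .
$$
Take norms, multiply by $\rho^{2m}/(2m)!$ and sum over $m$. We obtain
\begin{equation}\label{RF}
\langle\cR F_j(t)\rangle_\rho\leq C|F_j|_\rho\qquad\forall t\in[t_{j+1},T].
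\end{equation}

\emph{Step 2: the oscillatory tails.} Let $W_0=0$ and, for $j\geq1$ and $t\geq t_{j+1}$,
$$
W_j(t)=\sum_{n\in\mathbb I,\ |n|>N_j}\Pi_n\sum_{i\leq j}\cR F_i(t).
$$
This is a free solution. By \eqref{gap}, \eqref{Fj} and \eqref{RF}, it satisfies $\|\Pi_nW_j(t)\|\leq Ce^{-R|n|}$. The eigenvectors have polynomially bounded norms in $Y_+$, and so do their pressure gradients in $L^2$, by Lemma~\ref{lemosc}. Hence
\begin{equation}\label{W}
\langle W_j(t)\rangle_R\leq C,\qquad \langle W_j(t)\rangle_r+|W_j|_{r,(t_{j+1},T)}\lesssim e^{-RN_j/4}.
\end{equation}

\emph{Step 3: the controls.} For $j\geq1$, let $\xi_j=W_{j-1}(t_{j+1})+\cR F_j(t_{j+1})$. Let $f_j$ be the control of Proposition~\ref{propcontrol} for the state $\xi_j$ at time $t_{j+1}$, with
$$
\mathbb J=\{n\in\mathbb I\mid|n|\leq N_j\},\qquad \ell=\min(\ell_0,|I_{j+1}|/5).
$$
It is supported in $I_{j+1}$, and \eqref{cost} gives $|f_j|_\rho\lesssim e^{h'N_j}\langle\xi_j\rangle_\rho$. Put $\gamma=\min(R/4,2\alpha)-h'$, so that $\gamma>\alpha$ by \eqref{param}. From \eqref{Fj}--\eqref{W},
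\begin{equation}\label{fj}
|f_j|_r\lesssim e^{-\gamma N_j},\qquad |f_j|_R\lesssim e^{h'N_j}.
\end{equation}
By induction on $j$, we have $\cR\sum_{i\leq j}(F_i+\cB f_i)=W_j$ for $t\geq t_{j+2}$. Indeed, this solution equals $\xi_j$ at time $t_{j+1}$, and $f_j$ removes everything except the oscillatory modes with $|n|>N_j$.

\emph{Step 4: the estimates.} Let $f=\sum_jf_j$, which lies in $L^2$ by \eqref{fj}, and let $X=\cR(F+\cB f)$. On smooth sources that vanish for $t\leq t_0$, the operator $\cR$ commutes with $\partial_t$. By Lemma~\ref{lemmax}, it is therefore bounded for the norms $|\cdot|_\rho$. By causality and Step 3,
$$
X=W_{j-1}+\cR(F_j+F_{j+1}+F_{j+2}+\cB f_j)\quad\text{on }I_{j+1}.
$$
Thus $|X|_{r,I_{j+1}}\lesssim e^{-\gamma N_j}$. At the larger radius we use the sum of all earlier sources:
$$
|X|_{R,I_{j+1}}\leq C\sum_{i\leq j+2}|F_i|_R+C\sum_{i\leq j}|f_i|_R\lesssim e^{h'N_j}.
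$$
On $I_0\cup I_1$, we have $X=\cR(F_1+F_2)$. Since $\gamma>\alpha$, $h'<\beta$ and $j^4=o(N_j)$, we conclude that $\|X\|_{\mathfrak X}\leq C$.
\end{proof}

\subsection{Main result on the nonlinear system}

\begin{theorem}\label{thmNL}
There is $K_\nu>0$, depending only on $\nu$, with the following property. Let $\omega\subset\Omega$ be a nonempty open set and let $T>K_\nu\operatorname{dist}(\omega,\Gamma)$. Then there are $\delta,C>0$ such that the following holds. Let $\eta_0\in H^3_\sharp$, $\eta_1\in H^1_\sharp$ and $u_0\in H^1(\Omega_{\eta_0})^2$ be real, with
\begin{gather*}
\dv u_0=0,\qquad u_0(x,0)=0,\qquad u_0(x,1+\eta_0(x))=\eta_1(x)e_2,\\
\varepsilon:=\|u_0\|_{H^1}+\|\eta_0\|_{H^3}+\|\eta_1\|_{H^1}\leq\delta .
\end{gather*}
Then there are a control $f\in L^2((0,T)\times\omega)$ with $\|f\|\leq C\varepsilon$, and a strong solution of \eqref{NL} starting at $(u_0,\eta_0,\eta_1)$, such that
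$$
u(T)=0,\qquad\eta(T)=0,\qquad\partial_t\eta(T)=0 .
$$
\end{theorem}

\begin{proof}
Set $K_\nu=8/\varepsilon_0$, and choose $t_0\in(0,T)$ such that $R=\varepsilon_0t_0>8h$. The transformed datum satisfies $\|X_0\|_\cD\leq C\varepsilon$. Let $X^{\rm fr}$ be given by Lemma~\ref{lemsmooth}. Let $\chi(t)$ be a Gevrey function of order $3/2$ that equals $1$ for $t\leq t_0$ and $0$ for $t\geq t_1$.

We look for $X=\chi X^{\rm fr}+\tilde X$, where $\tilde X\in\mathfrak X$ is extended by zero for $t\leq t_0$. Equation \eqref{abs} becomes
$$
\cP\tilde X=\mathcal G(\tilde X)+\cB f,\qquad \mathcal G(\tilde X)=\cN(\chi X^{\rm fr}+\tilde X)-\chi\,\cN(X^{\rm fr})-\chi'X^{\rm fr}.
$$
The source $\mathcal G(\tilde X)$ vanishes to infinite order at $t_0$, because $1-\chi$ and $\tilde X$ do. By Lemma~\ref{lemsmooth} and \eqref{NXF}, on a small ball of $\mathfrak X$ we have
\begin{align*}
\|\mathcal G(\tilde X)\|_{\mathfrak F}&\leq C\big(\varepsilon+\|\tilde X\|_{\mathfrak X}^2\big),\\
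\|\mathcal G(\tilde X_1)-\mathcal G(\tilde X_2)\|_{\mathfrak F}&\leq C\big(\varepsilon+\|\tilde X_1\|_{\mathfrak X}+\|\tilde X_2\|_{\mathfrak X}\big)\|\tilde X_1-\tilde X_2\|_{\mathfrak X}.
\end{align*}
Compose $\mathcal G$ with the real part of the map of Proposition~\ref{propsource}. For $\delta$ small, this is a contraction on a ball of real trajectories of radius $C'\varepsilon$.

Its fixed point gives a solution $X\in\cX(0,T)$ of \eqref{abs} with $X(0)=X_0$ and $\|f\|\leq C\varepsilon$. Since $\|X\|_{\cX(I_j)}\leq C\varepsilon e^{-\alpha N_j}$, we have $X(T)=0$. In the original variables, the control is supported in $\Phi(t,\overline{\omega_0})$. This set lies in the fluid, and it lies in $\omega$ when $\delta$ is small.
\end{proof}

\begin{remark}[Control regions touching the wall]
If $\overline\omega$ meets $\Gamma$, even at a single point, then $h=0$. Both systems are then null controllable in every time $T>0$, locally in the case of \eqref{NL}.
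\end{remark}

\section{Conclusion and open problems}\label{secC}

One scalar force in any open subset of the fluid brings both the fluid and a purely elastic wall to rest, for small data. For the linearized system, removing the structural damping creates a minimal time, equal to $h/c_\nu$. The following questions are not settled here.

\medskip
\noindent{\bf The nonlinear minimal time.}
Theorem~\ref{thmNL} gives the upper bound $K_\nu h$. We do not know whether \eqref{NL} is locally null controllable for all $T>h/c_\nu$. Theorem~\ref{thmL} also does not exclude a shorter time obtained with large controls.

\medskip
\noindent{\bf Other walls and geometries.}
The multipliers rely on the bound $C\sqrt\Lambda$ for the number of oscillatory eigenvalues of modulus at most $\Lambda$. This bound is not expected for a string, or for a plate bounding a three-dimensional fluid. A clamped beam in a nonperiodic domain would also require a substitute for the Fourier decomposition.

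\appendix

\section{Well-posedness: proof of Lemma~\ref{lemmax}}\label{appA}

\emph{Zero initial data.} Extend $F$ by zero for $t>T$. By Plancherel's theorem, it suffices to prove the resolvent estimate
\begin{equation}\label{res}
\|X\|_{Y_+}+|\lambda|\,\|X\|_{Y_-}+\|\nabla p\|\leq C\|F\|_Y\qquad\text{for }\Re\lambda=1 .
\end{equation}
The $L^\infty Y_0$ bound then follows from the trace theorem on the half-line.

Write $F=(F^1,F^2,F^3)$. Let $(v^D,p^D)$ solve the Stokes resolvent problem with source $F^1$ and homogeneous Dirichlet conditions. The standard estimate is
\begin{equation}\label{stokes}
|\lambda|\,\|v^D\|+\|v^D\|_{H^2}+\|\nabla p^D\|\leq C\|F^1\| .
\end{equation}
This settles the mode $k=0$. For $n=|k|\geq1$, we have $(v,p)=(v^D,p^D)+w(V,Q)$. With $G=F^3+p^D(1)$, the remaining equations are
\begin{equation}\label{beam}
\lambda\eta=w+F^2,\qquad(\lambda+Z_k)w+n^4\eta=G .
\end{equation}
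Hence $d_kw=G-n^4F^2/\lambda$.

Put $\mu=n+|\lambda|/n$. Applying \eqref{stokes} to $V-V^0$, and then the trace inequality to $Q$, we get
\begin{equation}\label{Vbound}
|\lambda|\,\|V\|+\|V\|_{H^2}+\|\nabla Q\|\leq Cn^{1/2}\mu,\qquad|Z_k|\leq C\mu .
\end{equation}
By \eqref{trace}, $\|\nabla V\|^2\geq n^2\|V\|^2\geq n$. So \eqref{Z} gives
$$
\Re d_k\geq1+\nu n,\qquad \Im d_k=\Im\lambda\,\big(1+\|V\|^2-n^4/|\lambda|^2\big).
$$
If $|\lambda|\leq2n^2$, the first relation yields $|d_k|\geq C^{-1}\mu$. If $|\lambda|\geq2n^2$, the two together yield $|d_k|\geq\frac34|\lambda|\geq C^{-1}\mu$.

Next, for $M$ large and $|\lambda|\leq n^2/M$, \eqref{Vbound} gives $|d_k|\geq n^4/(2|\lambda|)$. For $|\lambda|\geq n^2/M$, we have $n^4/|\lambda|\leq Mn^2$. In both cases $\mu n^4/|\lambda d_k|\leq Cn^2$. Therefore
$$
n^{3/2}|w|+n^{-1/2}|\lambda w|=n^{1/2}\mu|w|\leq C\big(n^{1/2}|G|+n^{5/2}|F^2|\big)\leq C\|F\|_Y ,
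$$
where the last norm is that of the $k$th mode. The bounds on $v$ and $p$ now follow from \eqref{stokes} and \eqref{Vbound}. The two equations \eqref{beam} bound $n^{3/2}|\lambda\eta|$ and $n^{7/2}|\eta|$. Summing over $k$ proves \eqref{res}.

\emph{General initial data.} Let $X_0=(v_0,\eta_0,w_0)\in\cD$. In each mode, let $(\eta^0,w^0)$ be $e^{-|k|t}$ times the solution of $\dot\eta=w$, $\dot w=-k^4\eta$ with data $(\eta_0,w_0)$. Then
$$
(\eta^0,w^0)\in L^2(H^{7/2}\times H^{3/2})\cap H^1(H^{3/2}\times H^{-1/2})\quad\text{on }(0,\infty).
$$
The errors $-|k|\eta^0$ and $-|k|w^0$ in the two beam equations lie in $L^2H^{5/2}$ and $L^2H^{1/2}$. Let $v^0$ be the sum of $w^0V^0$ and of the Dirichlet Stokes flow starting at $v_0-w_0V^0\in H^1_0$. Take zero pressure. The trajectory $X^0=(v^0,\eta^0,w^0)$ starts at $X_0$, and
$$
\|X^0\|_{\cX(0,\infty)}+\|\cP X^0\|_{L^2(0,\infty;Y)}\leq C\|X_0\|_\cD .
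$$
The solution is $X=X^0+\cR(F-\cP X^0)$. \qed

\section{Ingham--M\"untz multipliers}\label{appB}

The construction is the classical one of the moment method \cite{FR}. Fix an even, nonnegative function $\varrho\in C_c^\infty(-1,1)$ of Gevrey order $3/2$, with $\int\varrho=1$. Then $\hat\varrho(z)=\int\varrho(t)\cosh(zt)\,dt\geq1$ for real $z$. Moreover $|\hat\varrho(i\tau)|\leq Ce^{-a|\tau|^{2/3}}$ for real $\tau$, with some $a>0$.

\begin{lemma}\label{lemmult}
Let $(z_j)$ be a family of nonzero complex numbers such that $\#\{j\mid|z_j|\leq s\}\leq C_0\sqrt s$ for all $s>0$. For $0<\ell\leq1$, there is $\theta\in C_c^\infty(-\ell,\ell)$ with
\begin{equation}\label{thetahat}
\hat\theta(z)=\hat\varrho(\ell z)\prod_j\Big(1-\frac z{z_j}\Big).
\end{equation}
For every $R\geq0$, one has $|\theta|_R\leq Ce^{C\ell^{-2}}$, where $C$ depends only on $C_0$ and $R$.
\end{lemma}

\begin{proof}
The logarithm of the modulus of the product is at most
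$$
\sum_j\log\Big(1+\frac{|z|}{|z_j|}\Big)\leq\int_0^\infty\frac{C_0\sqrt s\,|z|}{s(s+|z|)}\,ds=\pi C_0\sqrt{|z|}.
$$
So the right-hand side of \eqref{thetahat} is entire, has exponential type less than $\ell$, and decays rapidly on the imaginary axis. The Paley--Wiener theorem gives $\theta$. By Fourier inversion,
$$
|\theta|_R\leq\frac1{2\pi}\int_{\mathbb R}\cosh\big(R\sqrt{|\tau|}\big)|\hat\theta(i\tau)|\,d\tau\leq C\int_{\mathbb R}e^{(R+\pi C_0)\sqrt{|\tau|}-a|\ell\tau|^{2/3}}\,d\tau .
$$
Young's inequality gives $(R+\pi C_0)\sqrt{|\tau|}\leq\frac a2|\ell\tau|^{2/3}+C\ell^{-2}$, and the bound follows.
\end{proof}

The empty family gives the bump functions $\ell^{-1}\varrho(t/\ell)$ used in Proposition~\ref{propsource}.

\begin{thebibliography}{99}
\bibitem{BDZ} M. Badra, J. Dard\'e, E. Zongo, Controllability of a fluid-structure interaction system governed by the heat and damped beam equations, arXiv:2506.16880, 2025.
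\bibitem{BT} M. Badra, T. Takahashi, Gevrey regularity for a system coupling the Navier--Stokes system with a beam equation, \emph{SIAM J. Math. Anal.} 51 (2019).
\bibitem{BKL} K. Beauchard, A. Koenig, K. Le Balc'h, Null-controllability of linear parabolic-transport systems, \emph{J. \'Ec. polytech. Math.} 7 (2020).
\bibitem{BBGO} A. Benabdallah, F. Boyer, M. Gonz\'alez-Burgos, G. Olive, Sharp estimates of the one-dimensional boundary control cost for parabolic systems and application to the $N$-dimensional boundary null controllability in cylindrical domains, \emph{SIAM J. Control Optim.} 52 (2014).
\bibitem{BuT1} R. Buffe, T. Takahashi, Controllability of a simplified fluid-structure interaction system, arXiv:2109.00490, 2021.
\bibitem{BuT2} R. Buffe, T. Takahashi, Controllability of a fluid-structure interaction system coupling the Navier--Stokes system and a damped beam equation, \emph{C. R. Math.} 361 (2023).
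\bibitem{BuT3} R. Buffe, T. Takahashi, Controllability with one scalar control of a system of interaction between the Navier--Stokes system and a damped beam equation.
\bibitem{Dol} S. Dolecki, Observability for the one-dimensional heat equation, \emph{Studia Math.} 48 (1973).
\bibitem{FR} H. O. Fattorini, D. L. Russell, Exact controllability theorems for linear parabolic equations in one space dimension, \emph{Arch. Rational Mech. Anal.} 43 (1971).
\bibitem{Han} S. W. Hansen, Boundary control of a one-dimensional linear thermoelastic rod, \emph{SIAM J. Control Optim.} 32 (1994).
\bibitem{LR} G. Lebeau, L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995), 335--356.
\bibitem{LZ} G. Lebeau, E. Zuazua, Null-controllability of a system of linear thermoelasticity, \emph{Arch. Rational Mech. Anal.} 141 (1998), 297--329.
\bibitem{LPT} H. Lhachemi, C. Prieur, E. Tr\'elat, Controllability of wave--heat and heat--wave cascades, arXiv:2601.18212, 2026.
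\bibitem{LiZ} J.-L. Lions, E. Zuazua, Approximate controllability of a hydro-elastic coupled system, \emph{ESAIM Control Optim. Calc. Var.} 1 (1996).
\bibitem{LTT} Y. Liu, T. Takahashi, M. Tucsnak, Single input controllability of a simplified fluid-structure interaction model, \emph{ESAIM Control Optim. Calc. Var.} 19 (2013).
\bibitem{Mil} L. Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010), 1465--1485.
\bibitem{Naz} F. L. Nazarov, Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type, \emph{St. Petersburg Math. J.} 5 (1994).
\bibitem{Pon} L. S. Pontryagin, Hermitian operators in spaces with indefinite metric, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 8 (1944).
\bibitem{Ray} J.-P. Raymond, Feedback stabilization of a fluid-structure model, \emph{SIAM J. Control Optim.} 48 (2010).
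\bibitem{ZZ} X. Zhang, E. Zuazua, Polynomial decay and control of a 1-d hyperbolic-parabolic coupled system, \emph{J. Differential Equations} 204 (2004).
\end{thebibliography}

\end{document}
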